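\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\numberwithin{theorem}{section}
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\FF}{\mathbb F}
\newcommand{\HH}{\mathbb H}
\newcommand{\PP}{\mathbb P}
\newcommand{\half}{\tfrac12}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Sp}{Sp}

\title{\textbf{Complexity of the relations among theta constants}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent It is a classical question whether Riemann's quartic relations generate all relations among theta constants. We prove that they do not in any genus $g\geq 10$, and that for large $g$ equations of degree at least $g$ are needed, even scheme-theoretically. In contrast, at every level $2^k\geq 8$ and in every genus, Riemann's relations define the variety of theta constants as a set.
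\end{abstract}

\section{Introduction}

\noindent The standard projective coordinates on moduli spaces of abelian varieties are the {\it theta constants}
$$
\theta[\alpha](\tau)=\sum_{x\in \alpha'+\ZZ^g}\exp\big(\pi i\, x^{T}\tau x+2\pi i\, x\cdot\alpha''\big),\qquad \alpha=(\alpha',\alpha'')\in\QQ^{g}\times\QQ^g,
$$
where $\tau$ lies in the Siegel upper half space $\HH_g$. The classical case is that of half-integral characteristics $\alpha$. In genus one there are then three nonzero theta constants, tied by Jacobi's identity $\theta_{00}^4=\theta_{01}^4+\theta_{10}^4$. Its extensions to higher genus are the quartic {\it Riemann relations}.

Finding all relations among theta constants is an old problem; see the survey \cite{Gru}. The natural candidate for an answer is that they all follow from Riemann's. This can be asked for ideals, for schemes, or for sets. To our knowledge, none of the three versions had been decided for general $g$ at any finite level that is a power of two.

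For an even integer $n\geq 4$, the theta constants {\it of level $n$} are those with characteristic in
$$W_n=\tfrac2n\ZZ^g\times\half\ZZ^g.$$
Thus the classical case is $n=4$. They parametrize a projective variety $X_{g,n}$, whose ideal we denote by $I_{g,n}$.

\begin{definition}[{\bf Theta complexity}]
The theta complexity $\phi(g,n)$ is the least integer $d$ such that $I_{g,n}$ is generated in degree at most $d$.
\end{definition}

\begin{maintheorem}\leavevmode
\begin{enumerate}
\item[(i)] For every $g\geq 10$, the Riemann relations do not generate $I_{g,4}$.
\item[(ii)] Let $n\geq4$ be even. For all sufficiently large $g$, the elements of $I_{g,n}$ of degree less than $g$ do not define $X_{g,n}$ as a scheme. In particular, $\phi(g,n)\geq g$.
\item[(iii)] Let $n\geq 8$ be a power of two. For every $g$, the common zeros of the Riemann relations are exactly the points of $X_{g,n}$.
\end{enumerate}
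\end{maintheorem}

Among the multiples of $8$, statement (iii) holds only for the powers of two; see Remark \ref{rem:odd}. We do not decide the set-theoretic question for $n=4$, nor generation for $3\leq g\leq 9$.

\vspace{3mm}
\noindent{\bf Earlier contributions.}

\noindent Igusa \cite{Ig64, Ig72} identified the normalization of the ring of theta constants with a ring of Siegel modular forms. Salvati Manni \cite{SM} determined the relations of degree four at the classical level. Freitag and Oura \cite{FO} found a relation of degree $24$ among the second order theta constants of genus four.

The work closest to ours is Mumford's. For $8\mid n$, he proved that the moduli space of abelian varieties with theta structure is an open subscheme of the scheme defined by the Riemann relations \cite{Mum2}. Kempf \cite{Ke} weakened the divisibility assumption. These results leave room for further components. Mumford classified all solutions only in the limit where the relations of all levels $2^k$ are imposed simultaneously \cite{Mum3}. We prove that every solution at a single level $2^k\geq 8$ extends to this limit, and then apply his classification. The reading of the Riemann relations as rank one conditions (Lemma \ref{lem:factor}) is also due to Mumford. The isolation of a theta series by one Fourier coefficient (Lemma \ref{lem:rigid}) is familiar from the theory of singular modular forms \cite{Fr}.

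Several families of varieties of growing dimension are known to have equations of bounded degree. Examples are the moduli spaces of points on a line \cite{HMSV} and Segre varieties, for which even the syzygies stabilize \cite{Sn}. Our language of tables, moves and flows is taken from Micha{\l}ek and Ventura \cite{MV}, who proved quartic generation for the Kimura $3$-parameter model, as conjectured in \cite{SS}. They write monomials as {\it tables} of group elements and relations as {\it moves} on a few rows, and they use counting arguments to find a small move in every large table. Theta constants admit a similar description, but here counting gives the opposite answer: most large tables admit no small move. This proves (ii), and a coarser count proves (i). For (iii), the Riemann relations yield quadratic exchanges on {\it flows} of length four in an elementary abelian $2$-group. We show that these exchanges control all the signs that appear when the level is raised.

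\vspace{3mm}
\noindent{\bf Plan of the article.}

\noindent Section \ref{sec:notation} sets up the relations, the tables and the flows. Section \ref{sec:structure} outlines the argument, and the three statements are proved in Sections \ref{sec:classical}, \ref{sec:rigid} and \ref{sec:extension}. The results that we quote are collected in the Appendix.

\section{Preliminaries and notation}\label{sec:notation}

\noindent{\bf Characteristics.}\\
Throughout, $r=g(g+1)/2$ and $\Lambda=\ZZ^{2g}$. For $\alpha,\beta\in\QQ^{2g}$ and $\lambda\in\Lambda$ we put
$$
e(\alpha,\beta)=\exp\big(2\pi i(\alpha'\cdot\beta''-\alpha''\cdot\beta')\big),\qquad \varepsilon(\lambda)=(-1)^{\lambda'\cdot\lambda''}.
$$
We use the normalization $\Theta_\tau(\alpha)=\exp(-\pi i\,\alpha'\cdot\alpha'')\,\theta[\alpha](\tau)$. The function $\Theta=\Theta_\tau$ satisfies
\begin{equation}\label{eq:lin}
\Theta(-\alpha)=\Theta(\alpha),\qquad \Theta(\alpha+\lambda)=\varepsilon(\lambda)\,e(\alpha,\lambda/2)\,\Theta(\alpha)\quad(\lambda\in\Lambda).
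\end{equation}
Let $E_n$ be the vector space of functions $W_n\to\CC$ satisfying \eqref{eq:lin}, and let $S$ be the ring of polynomial functions on $E_n$. The prime ideal $I_{g,n}\subset S$ is generated by the forms that vanish at all $\Theta_\tau|_{W_n}$, and $X_{g,n}\subset\PP(E_n)$ is its variety.

\vspace{3mm}
\noindent{\bf Riemann relations.}\\
In this normalization, Riemann's theta formula reads \cite[\S\S10, 12]{Mum3}
\begin{equation}\label{eq:R}
\prod_{j=1}^4\Theta(\alpha_j)=2^{-g}\sum_{\eta}e(m,\eta)\prod_{j=1}^4\Theta(\alpha_j-m+\eta),\qquad m=\half\sum_{j=1}^4\alpha_j .
\end{equation}
Here and below, a sum over $\eta$ runs through representatives of $\half\Lambda/\Lambda$.

\begin{definition}[{\bf Solutions}]
Let $W$ be a subgroup of $\QQ^{2g}$ containing $\half\Lambda$. A \textnormal{solution on $W$} is a function $\Theta:W\to\CC$ that satisfies \eqref{eq:lin}, and satisfies \eqref{eq:R} whenever $\alpha_1,\dots,\alpha_4,m\in W$. For $W=W_n$, these instances of \eqref{eq:R} are the \textnormal{Riemann relations} of level $n$.
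\end{definition}

\noindent{\bf Flows.}\\
As in \cite{MV}, a {\it flow} in an abelian group is a sequence of elements with sum zero. The condition $m\in W$ says that $(\alpha_1,\dots,\alpha_4)$ is a flow in $W/2W$. The quadruples on the right side of \eqref{eq:R} are then flows too.

\vspace{3mm}
\noindent{\bf Tables, lifts, and moves.}\\
The discrete Fourier transform
$$
\Theta\big(\tfrac{2b}{n},\tfrac c2\big)=\exp\big(-\pi i\,\tfrac{b\cdot c}{n}\big)\sum_{a\equiv b \bmod n/2}\exp\big(2\pi i\,\tfrac{a\cdot c}{n}\big)\,Q_a
$$
identifies $E_n$ with the space of even functions $a\mapsto Q_a$ on $(\ZZ/n)^g$. So $S$ is the polynomial ring in the variables $Q_a=Q_{-a}$. At $\Theta_\tau$, the variable $Q_a$ takes the value
$$
q_a(\tau)=\sum_{x\in\ZZ^g,\ x\equiv a\bmod n}\exp\big(4\pi i\,x^T\tau x/n^2\big).
$$
Let $e_1,\dots,e_g$ be the standard basis. Order the terms of these series by $|x|^2$. Then $q_0$ has leading term $1$, while the $r$ series $q_{e_j}$ and $q_{e_j+e_l}$, $j<l$, have algebraically independent leading terms. Hence $\dim X_{g,n}=r$.

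A {\it table} is a matrix $T$ over $\ZZ/n$ with $g$ columns, considered up to permutations and sign changes of the rows. Tables with $d$ rows $t_1,\dots,t_d$ correspond bijectively to monomials $Q_T=Q_{t_1}\cdots Q_{t_d}$. A {\it lift} of a matrix representing $T$ is an integer matrix $Y$ congruent to it modulo $n$. We have
\begin{equation}\label{eq:fourier}
Q_T(\Theta_\tau)=\sum_{\text{lifts }Y}\exp\big(4\pi i\,\tr(Y^TY\tau)/n^2\big).
\end{equation}
A {\it move} replaces $Y$ by an integer matrix of the same size with the same Gram matrix $Y^TY$. By \eqref{eq:fourier}, terms of two monomials can cancel only through a move.

\vspace{3mm}
\noindent{\bf Pauli matrices.}\\
We index the coordinates of $\CC^{2^g}$ by $k\in\FF_2^g$ and write $h\cdot h'=\sum_k h_kh'_k$. For $\eta=(a/2,b/2)\in\half\Lambda$ define the matrix $U_\eta$ by
$$(U_\eta h)_k=i^{-a\cdot b}(-1)^{a\cdot k}h_{k+b}.$$
A direct computation gives
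$$
U_\eta U_\zeta=e(\eta,\zeta)U_{\eta+\zeta},\qquad U_\eta^T=\varepsilon(2\eta)U_\eta,\qquad U_\lambda=1\quad(\lambda\in\Lambda).
$$
In particular $U_\eta^2=1$ and $U_{-\eta}=U_\eta$. As $\eta$ runs through $\half\Lambda/\Lambda$, the $U_\eta$ form a basis of the matrix algebra that is orthogonal for the trace form. Therefore
\begin{equation}\label{eq:parseval}
\tr(AA')=2^{-g}\sum_\eta\tr(U_\eta A)\tr(U_\eta A').
\end{equation}

\section{Complexity of theta constants}

\subsection{Structure of the proof}\label{sec:structure}

Statements (i) and (ii) come from comparing two counts. The variety $X_{g,n}$ has dimension $r$ but lies in a space of dimension exponential in $g$. Its Hilbert function is accordingly small: by Proposition \ref{prop:hilbert},
\begin{equation}\label{eq:hilbert}
\dim (S/I_{g,n})_D\leq\Big(\frac{n^4g(D+r)}{64}\Big)^{r}\qquad(g\geq2).
\end{equation}
For $D$ of order $g^2$ this is far less than the number of tables with $D$ rows. We show that the relations of small degree are too scarce to account for the difference.

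Statement (iii) is proved by induction along a chain of lattices of characteristics. Given a solution on $W$, we look for its values on a new coset $C$ of $W$. The Factorization Lemma provides a candidate $B(\alpha,\beta)$ for the product of two new values, up to sign. The Exchange Lemma shows that these candidates are compatible along flows of length four. The Support Lemma guarantees that there are enough such flows, and the Sign Lemma then fixes all the signs at once. Iterating, we reach infinite level, where Mumford's classification applies.

\subsection{The classical level}\label{sec:classical}

\begin{proof}[Proof of the Main Theorem (i)]
Let $n=4$, and let $J\subset S$ be the ideal generated by the Riemann relations. As variables we take the values $\Theta(\alpha)$ at representatives of the $N=2^{g-1}(2^g+1)$ classes in $\half\Lambda/\Lambda$ with $\varepsilon(2\alpha)=1$. The remaining values vanish by \eqref{eq:lin}.

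Every monomial of a Riemann relation is a flow in $\half\Lambda/\Lambda$. A flow of length four either consists of two equal pairs, or has four distinct entries, any three of which determine the last. So the Riemann relations span a space of dimension at most
$$
\binom{N+1}{2}+\frac14\binom N3=\frac{N^3+9N^2+10N}{24}\leq\frac{(N+3)^3}{24}.
$$
Since $r\geq7$, it follows that
$$
\frac{\dim J_r}{\dim S_r}\leq\frac{(N+3)^3}{24}\cdot\frac{\dim S_{r-4}}{\dim S_r}
=\frac{(N+3)^3\binom r4}{(N+r-1)\cdots(N+r-4)}\leq\frac1N\binom r4 .
$$
We claim that for $g\geq10$,
$$
\binom r4\leq\frac23N\qquad\text{and}\qquad 8gr(r+1)\leq N .
$$
For $g=10$ we have $r=55$ and $N=524800$, and the left sides equal $341055$ and $246400$. When $g\geq 10$ increases by one, each of $g,r-3,\dots,r+1$ grows by a factor at most $5/4$. Meanwhile $N$ grows by a factor larger than $3>(5/4)^4$. This proves the claim.

Using $r!\leq((r+1)/2)^r$, we conclude that
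$$
\dim(S/J)_r\geq\frac13\dim S_r\geq\frac{N^r}{3\,r!}\geq\frac13(16gr)^r>(8gr)^r .
$$
By \eqref{eq:hilbert} we have $\dim(S/I_{g,4})_r\leq(8gr)^r$. Hence $J_r\neq(I_{g,4})_r$.
\end{proof}

\subsection{Tables without small moves}\label{sec:rigid}

In this section $n\geq4$ is any even integer.

\begin{definition}[{\bf Free tables}]
A table with rows $t_1,\dots,t_k$ is \textnormal{free} if every $c\in\ZZ^k$ with $\sum c_j^2\leq n^2$ and $\sum c_jt_j=0$ belongs to $n\ZZ^k$.
\end{definition}

A free table has no zero row, and any subset of its rows is again a free table.

\begin{lemma}[{\bf Rigidity Lemma}]\label{lem:rigid}
Let $T$ be a free table with $k<g$ rows, and let $d\geq k$. Then the monomial $Q_0^{d-k}Q_T$ has coefficient zero in every element of $I_{g,n}$.
\end{lemma}

\begin{proof}
We first find a lift $Y$ of $T$ with $Y\ZZ^g\supset n\ZZ^k$. Take any lift $Y_0$ and bring it to Smith normal form, $A_1Y_0A_2=(\diag(s_1,\dots,s_k)\,|\,0)$. Put $n_j=\gcd(s_j,n)$ and write $s_j\equiv n_ju_j$ with $u_j$ a unit modulo $n$. Since $k<g$, we can form the matrix
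$$\diag\big(u_1,\dots,u_k,(u_1\cdots u_k)^{-1},1,\dots,1\big)\in \mathrm{SL}_g(\ZZ/n)$$
and lift it to $A_3\in\mathrm{SL}_g(\ZZ)$. Then $Y=A_1^{-1}(\diag(n_1,\dots,n_k)\,|\,0)A_3A_2^{-1}$ is as required.

Let $Y'$ be an integer $d\times g$ matrix with $Y'^TY'=Y^TY$. Then $|Y'v|=|Yv|$ for all real vectors $v$, and $Y$ has rank $k$. Hence $Y'=RY$ for a real $d\times k$ matrix $R$ with orthonormal columns. The matrix $nR$ is integral, because $R(n\ZZ^k)\subset Y'\ZZ^g$.

Let $c$ be a row of $nR$. The rows of $R$ have length at most one, so $\sum c_j^2\leq n^2$. Moreover $cY$ is a row of $nY'$, so $\sum c_jt_j=0$. As $T$ is free, $c\in n\ZZ^k$. Thus $R$ is an integer matrix with orthonormal columns. This means that $Y'$ arises from $Y$ by inserting zero rows, permuting the rows and changing their signs.

By \eqref{eq:fourier}, the exponential attached to the Gram matrix $Y^TY$ therefore occurs in $Q_0^{d-k}Q_T$, with positive coefficient, and in no other monomial of degree $d$. The lemma follows from the uniqueness of Fourier expansions.
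\end{proof}

\begin{lemma}[{\bf Counting Lemma}]\label{lem:count}
If $(2D+1)^{n^2}\leq2^{g-1}$, then there are at least $n^{gD}/(2^{D+1}D!)$ free tables with $D$ rows.
\end{lemma}

\begin{proof}
A vector $c\in\ZZ^D$ with $\sum c_j^2\leq n^2$ is a sum of at most $n^2$ signed basis vectors. So there are at most $(2D+1)^{n^2}$ such vectors. If $c\notin n\ZZ^D$, the equation $\sum c_jt_j=0$ holds for at most a fraction $2^{-g}$ of all $D\times g$ matrices over $\ZZ/n$. Hence at least half of these matrices are free. Each table is represented by at most $2^DD!$ matrices.
\end{proof}

\begin{proof}[Proof of the Main Theorem (ii)]
We work in the affine chart $Q_0=1$. Let $\mathcal A$ be its coordinate ring and $\mathfrak m$ the ideal of the origin. Let $\mathfrak i\subset\mathcal A$ be the dehomogenization of $I_{g,n}$, and let $\mathfrak j\subset\mathfrak i$ be generated by the dehomogenized forms of $I_{g,n}$ of degree less than $g$. It suffices to show that $\mathfrak j\neq\mathfrak i$.

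Put $D=g^2$, and let $T$ be a free table with $D$ rows. Every monomial dividing $Q_T$ comes from a free table. By the Rigidity Lemma, no such monomial occurs in a generator of $\mathfrak j$. So the coefficient of $Q_T$ vanishes on all of $\mathfrak j+\mathfrak m^{D+1}$. Consequently, the monomials of the free tables with $D$ rows are linearly independent modulo this ideal. For fixed $n$ and large $g$ the Counting Lemma applies, and gives
$$
\log\dim \mathcal A/(\mathfrak j+\mathfrak m^{D+1})\geq g^3\log n-O(g^2\log g).
$$
On the other hand, $\mathcal A/(\mathfrak i+\mathfrak m^{D+1})$ is spanned by polynomials of degree at most $D$, so it is a quotient of $(S/I_{g,n})_D$. By \eqref{eq:hilbert}, the logarithm of its dimension is $O(g^2\log g)$. Hence $\mathfrak j\neq\mathfrak i$ for large $g$.
\end{proof}

\subsection{Extension of solutions}\label{sec:extension}

In this section $W\subset\QQ^{2g}$ is a lattice containing $\half\Lambda$, and $\Theta$ is a solution on $W$. We do not assume that $\Theta$ comes from an abelian variety. By a {\it coset} we mean a coset of $W$ in $\half W$. Each coset $C$ satisfies $C=-C$, and $W\cup C$ is a lattice.

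\subsubsection{Preliminary lemmas}

\begin{lemma}[{\bf Factorization Lemma}]\label{lem:factor}
There is an even map $f:\half W\to\CC^{2^g}$ such that
\begin{equation}\label{eq:equiv}
U_\eta f(u)=e(\eta,u)f(u+\eta)\qquad(\eta\in\half\Lambda),
\end{equation}
and such that $\Theta(u+v)\Theta(u-v)=f(u)\cdot f(v)$ whenever $u$ and $v$ lie in the same coset.
\end{lemma}

\begin{proof}
We treat one coset at a time, and all of $u,v,u',v'$ lie in it. Define a matrix $M(u,v)$ by
$$
\tr\big(U_\eta M(u,v)\big)=e(\eta,u)\,\Theta(u+v+\eta)\,\Theta(u-v+\eta)\qquad(\eta\in\half\Lambda).
$$
This is consistent, since replacing $\eta$ by $\eta+\lambda$ multiplies both sides by the sign $e(\eta,\lambda)$. Pairing with all $U_\eta$, we check that
\begin{equation}\label{eq:M}
U_\zeta M(u,v)=e(\zeta,u)M(u+\zeta,v),\qquad M(-u,v)=M(u,v),\qquad M(v,u)=M(u,v)^T.
\end{equation}
The first identity follows from $U_\eta U_\zeta=e(\eta,\zeta)U_{\eta+\zeta}$. The second follows from $U_{-\eta}=U_\eta$ and the evenness of $\Theta$. For the third we use $U_\eta^T=\varepsilon(2\eta)U_\eta$ together with
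$$\Theta(v-u+\eta)=\varepsilon(2\eta)\,e(\eta,u-v)\,\Theta(u-v+\eta),$$
which is a consequence of \eqref{eq:lin}.

Apply \eqref{eq:R} to $(u+v,\,u-v,\,u'+v',\,u'-v')$, for which $m=u+u'\in W$. Its right side is
$$2^{-g}\sum_\eta\tr\big(U_\eta M(-u',v)\big)\tr\big(U_\eta M(-u,v')\big).$$
By \eqref{eq:parseval} and \eqref{eq:M}, the relation becomes
$$\tr M(u,v)\,\tr M(u',v')=\tr\big(M(u',v)M(u,v')\big).$$
Now translate $u$ and $u'$ independently by $\half\Lambda$. As the $U_\zeta$ span all matrices, we obtain
$$
\tr\big(AM(u,v)\big)\tr\big(A'M(u',v')\big)=\tr\big(A'M(u',v)\,A\,M(u,v')\big)
$$
for all $A,A'$. For matrix units this reads
$$M_{jk}(u,v)M_{j'k'}(u',v')=M_{j'k}(u',v)M_{jk'}(u,v').$$
So the symmetric array $M_{jk}(u,v)$, with rows $(u,j)$ and columns $(v,k)$, has rank at most one. Hence $M(u,v)=f(u)f(v)^T$ for some map $f$ on the coset. By \eqref{eq:M}, this map is even and satisfies \eqref{eq:equiv}. Taking the trace gives the last assertion.
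\end{proof}

We fix such a map $f$. For $\alpha,\beta$ in the same coset, put
$$B(\alpha,\beta)=f\Big(\frac{\alpha+\beta}2\Big)\cdot f\Big(\frac{\alpha-\beta}2\Big).$$

\begin{lemma}\label{lem:B}
The function $B$ is symmetric, satisfies \eqref{eq:lin} in each variable, and equals $\Theta(\alpha)\Theta(\beta)$ on $W\times W$. If $\alpha_1,\alpha_2$ lie in one coset, $\alpha_3,\alpha_4$ lie in one coset, and $m=\half\sum\alpha_j$, then
\begin{equation}\label{eq:RB}
B(\alpha_1,\alpha_2)B(\alpha_3,\alpha_4)=2^{-g}\sum_\eta e(m,\eta)\,B(\alpha_1^\eta,\alpha_2^\eta)B(\alpha_3^\eta,\alpha_4^\eta),\qquad \alpha_j^\eta=\alpha_j-m+\eta .
\end{equation}
\end{lemma}

\begin{proof}
Symmetry and evenness hold because $f$ is even. The values on $W\times W$ are given by the Factorization Lemma. For $\alpha=u+v$, $\beta=u-v$ and $\eta=\lambda/2$, equation \eqref{eq:equiv} gives
$$
B(\alpha+\lambda,\beta)=e(u+v,\eta)\,U_\eta f(u)\cdot U_\eta f(v)=\varepsilon(\lambda)e(\alpha,\lambda/2)B(\alpha,\beta).
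$$
For \eqref{eq:RB}, write $(\alpha_1,\dots,\alpha_4)=(u+v,u-v,u'+v',u'-v')$ with $u,v,u',v'\in\half W$. Since $e(u,\eta)f(\eta-u)=U_\eta f(u)$, the right side equals
$$2^{-g}\sum_\eta\big(U_\eta f(u')\cdot f(v)\big)\big(U_\eta f(u)\cdot f(v')\big).$$
By \eqref{eq:parseval} this is $(f(u)\cdot f(v))(f(u')\cdot f(v'))$, which is the left side.
\end{proof}

\begin{lemma}[{\bf Exchange Lemma}]\label{lem:exchange}
Let $C$ be a coset and $W'=W\cup C$. If $\alpha_1,\dots,\alpha_4\in C$ form a flow in $W'/2W'$, then
$$B(\alpha_1,\alpha_2)B(\alpha_3,\alpha_4)=B(\alpha_1,\alpha_3)B(\alpha_2,\alpha_4).$$
In particular, for all $\alpha,\beta\in C$,
\begin{equation}\label{eq:square}
B(\alpha,\beta)^2=B(\alpha,\alpha)B(\beta,\beta).
\end{equation}
\end{lemma}

\begin{proof}
We have $m=\half\sum\alpha_j\in W'$. Replacing $\alpha_1$ by $-\alpha_1$ changes neither side, and it replaces $m$ by $m-\alpha_1$. So we may assume that $m\in C$. Then all $\alpha_j^\eta$ lie in $W$, and the right side of \eqref{eq:RB} is $2^{-g}\sum_\eta e(m,\eta)\prod_j\Theta(\alpha_j^\eta)$. This expression is symmetric in $\alpha_1,\dots,\alpha_4$. Equation \eqref{eq:square} is the case of the flow $(\alpha,\beta,\alpha,\beta)$.
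\end{proof}

An exchange carries information only where $B$ does not vanish, so we need to understand the support of $B$. For $a\in\ZZ^g$ write $\ell(a)=(a/2,0)$. The matrix $U_{\ell(a)}$ is diagonal, with entries $(-1)^{a\cdot k}$. If $W\supset W_8$, then $\ell(a)\in2W$.

\begin{definition}[{\bf Visible elements}]
An element $\alpha\in\half W$ is \textnormal{visible} if $B(\alpha+\ell(a),\alpha+\ell(a))\neq0$ for some $a\in\ZZ^g$.
\end{definition}

\begin{lemma}[{\bf Support Lemma}]\label{lem:support}
Suppose that $W\supset W_8$. If $\alpha$ and $\beta$ are visible, then so is $\alpha-\beta$.
\end{lemma}

\begin{proof}
For $a_1,a_2\in\ZZ^g$ put
$$
b_\alpha(a_1,a_2)=e\big(\half\ell(a_1+a_2),\alpha\big)\,B\big(\alpha+\ell(a_1),\alpha+\ell(a_2)\big).
$$
By \eqref{eq:lin}, this depends only on $a_1,a_2$ modulo $2$. Any four elements of the form $\alpha+\ell(a)$ have their sum in $2W$. By the Exchange Lemma, the symmetric matrix $b_\alpha$ has rank at most one, and it is nonzero because $\alpha$ is visible. So $b_\alpha(a_1,a_2)=h(a_1)h(a_2)$ for a nonzero function $h$ on $\FF_2^g$. In the same way, $b_\beta(a_1,a_2)=h'(a_1)h'(a_2)$ with $h'\neq0$.

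Choose $s$ such that $p(a)=h(a)h'(a+s)$ is not identically zero. The Fourier transform of the convolution $p*p$ is the square of that of $p$. Hence $(p*p)(d)\neq0$ for some $d$, which we represent in $\ZZ^g$. Put $w=\half\ell(d)\in W$. By \eqref{eq:equiv},
$$
b_\alpha(a+d,a)=e(\ell(a)+w,\alpha)\,f(\alpha+w+\ell(a))\cdot f(w)=e(w,\alpha)\sum_k(-1)^{a\cdot k}f_k(\alpha+w)f_k(w),
$$
and similarly for $\beta$. Summing over $a\in\FF_2^g$, we find
\begin{align*}
0\neq(p*p)(d)&=\sum_a b_\alpha(a+d,a)\,b_\beta(a+s+d,a+s)\\
&=2^g\,e(w,\alpha+\beta)\sum_k(-1)^{s\cdot k}f_k(\alpha+w)f_k(\beta+w)f_k(w)^2 .
\end{align*}
Thus the function $k\mapsto f_k(\alpha+w)f_k(\beta+w)$ is nonzero, and so is one of its Fourier coefficients. That is, $U_{\ell(a)}f(\alpha+w)\cdot f(\beta+w)\neq0$ for some $a$. By \eqref{eq:equiv}, this says that
$$B\big(\alpha+\beta+2w+\ell(a),\ \alpha-\beta+\ell(a)\big)\neq0 .$$
Now \eqref{eq:square} shows that $\alpha-\beta$ is visible.
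\end{proof}

\begin{lemma}[{\bf Sign Lemma}]\label{lem:sign}
Suppose that $W\supset W_8$. Let $C$ be a coset and $W'=W\cup C$. There are functions $x:C\to\CC$ and $t:W'/2W'\to\{\pm1\}$ such that
\begin{equation}\label{eq:sign}
x(\alpha)x(\beta)=t(\alpha+\beta)\,B(\alpha,\beta)\qquad(\alpha,\beta\in C).
\end{equation}
\end{lemma}

\begin{proof}
Let $\Sigma=\{\alpha\in C: B(\alpha,\alpha)\neq0\}$. We set $x=0$ outside $\Sigma$. By \eqref{eq:square}, it remains to achieve \eqref{eq:sign} on $\Sigma\times\Sigma$, and we may assume that $\Sigma$ contains an element $o$.

Write $\bar\alpha$ for the class of $\alpha-o$ in $W'/2W'$, and let $H=\{\bar\alpha:\alpha\in\Sigma\}$. Since $\ell(a)\in2W'$, the set $H$ is also the image of the visible elements of $C$. By the Support Lemma, the visible elements of $\half W$ form a group. Hence $H$ is a subgroup of $W'/2W'$.

Choose a square root $\rho$ of $B(o,o)$. For $\alpha,\beta\in\Sigma$ put
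$$y(\alpha)=\frac{B(o,\alpha)}{\rho},\qquad \omega(\alpha,\beta)=\frac{B(\alpha,\beta)}{y(\alpha)y(\beta)} .$$
By \eqref{eq:square} we have $y(\alpha)^2=B(\alpha,\alpha)$ and $\omega=\pm1$. Moreover $\omega(\alpha,\alpha)=\omega(o,\alpha)=1$, and the Exchange Lemma holds with $\omega$ in place of $B$.

If $\bar\alpha_1=\bar\alpha_2$, the flow $(\alpha_1,\beta,\alpha_2,\beta)$ gives $\omega(\alpha_1,\beta)\omega(\alpha_2,\beta)=\omega(\alpha_1,\alpha_2)$. Taking $\beta=o$ shows that the right side is $1$. So $\omega$ descends to a symmetric function on $H\times H$.

Let $a,b,c\in H$. The flow $(a,b,a+b,0)$ gives $\omega(a,b)=\omega(a,a+b)$. The flow $(b,a,c,a+b+c)$ gives
$$\omega(a,b)\,\omega(c,a+b+c)=\omega(b,c)\,\omega(a,a+b+c).$$
Together they yield the cocycle identity
$$\omega(a,b)\,\omega(a+b,c)=\omega(b,c)\,\omega(a,b+c).$$
Thus $(\delta,a)(\delta',b)=(\delta\delta'\omega(a,b),a+b)$ is a group law on $\{\pm1\}\times H$. Every element has order at most two, because $\omega(a,a)=1$. So this group is a vector space over $\FF_2$, and its projection to $H$ has a linear section $a\mapsto(t(a),a)$. In other words,
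$$t(a)t(b)\omega(a,b)=t(a+b).$$
Extend $t$ by $1$ outside $H$, and put $x(\alpha)=t(\bar\alpha)y(\alpha)$ on $\Sigma$. As $\bar\alpha+\bar\beta$ is the class of $\alpha+\beta$, we obtain \eqref{eq:sign}.
\end{proof}

\subsubsection{Proof of the set-theoretic statement}

\begin{proposition}\label{prop:extend}
Let $W_8\subset W\subset W'$ be lattices with $[W':W]=2$. Every solution on $W$ extends to a solution on $W'$.
\end{proposition}

\begin{proof}
Write $W'=W\cup C$ and extend $\Theta$ to $C$ by the function $x$ of the Sign Lemma. If $x=0$, it satisfies \eqref{eq:lin} trivially. Otherwise fix $\beta$ with $x(\beta)\neq0$. The elements $\alpha$, $-\alpha$ and $\alpha+\lambda$ agree modulo $2W'$, so \eqref{eq:lin} for $x$ follows from \eqref{eq:sign} and Lemma \ref{lem:B}.

Let $\alpha_1,\dots,\alpha_4\in W'$ with $m\in W'$. Their sum lies in $2W'\subset W$, so an even number of them lie in $C$. The relation \eqref{eq:R} is symmetric in the $\alpha_j$. We may therefore assume that each of the pairs $(\alpha_1,\alpha_2)$ and $(\alpha_3,\alpha_4)$ lies in a single coset. Let $\nu\in\{0,1,2\}$ be the number of these pairs that lie in $C$.

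Among the pairs $(\alpha_1^\eta,\alpha_2^\eta)$ and $(\alpha_3^\eta,\alpha_4^\eta)$, the number lying in $C$ is $\nu$ if $m\in W$, and $2-\nu$ if $m\in C$. All four pairs have the same sum $d$ in $W'/2W'$. By \eqref{eq:sign} and $t(d)^2=1$, each side of \eqref{eq:R} equals $t(d)^\nu$ times the corresponding side of \eqref{eq:RB}. Hence \eqref{eq:R} holds.
\end{proof}

\begin{proof}[Proof of the Main Theorem (iii)]
The Riemann relations vanish on $X_{g,n}$. Conversely, let $\Theta$ be a nonzero solution on $W_n$. As $n$ is a power of two, the group $\ZZ[\half]^{2g}$ is the union of a chain of lattices that starts with $W_n\supset W_8$ and has all successive indices equal to two. By Proposition \ref{prop:extend}, $\Theta$ extends along this chain. Each instance of \eqref{eq:lin} or \eqref{eq:R} lives in one lattice of the chain, so we obtain a solution on $\ZZ[\half]^{2g}$. By Corollary \ref{cor:mumford}, $\Theta$ defines a point of $X_{g,n}$.
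\end{proof}

Combining (ii) and (iii) gives the following.

\begin{corollary}
Let $n\geq8$ be a power of two. The projective scheme defined by the Riemann relations of level $n$ is irreducible for every $g$, and it is not reduced for large $g$.
\end{corollary}

\begin{remark}\label{rem:odd}
Statement (iii) fails for $n=sn_0$ with $4\mid n_0$ and $s>1$ odd. Indeed, $W_n/W_{n_0}$ has odd order. So in \eqref{eq:R} all $\alpha_j$ lie in $W_{n_0}$ if and only if all $\alpha_j-m$ do, and in that case $m\in W_{n_0}$. Hence a solution on $W_{n_0}$, extended by zero, is a solution on $W_n$. This gives an $r$-dimensional family of solutions inside a hyperplane that does not contain $X_{g,n}$. Such a family cannot lie in $X_{g,n}$. Degenerate solutions of this kind are studied in \cite{FLR}.
\end{remark}

\section{Appendix}

Here we state the known results used above and put them in the form we need.

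\vspace{3mm}
\noindent{\bf The Hilbert function.}\\
Let $n\geq4$ be even. Igusa's group $\Gamma(n,2n)$ has index $4^g$ in the principal congruence subgroup $\Gamma(n)\subset\Sp_{2g}(\ZZ)$, and it does not contain $-1$. Put $\iota=[\Sp_{2g}(\ZZ):\pm\Gamma(n,2n)]$. We use three facts.
\begin{enumerate}
\item[(a)] By the theta transformation formula \cite[Chapter V]{Ig72}, for $8\mid D$ a form of degree $D$ in the functions $q_a(n\tau/4)=\theta[(a/n,0)](n\tau)$ is a modular form of weight $D/2$ for $\Gamma(n,2n)$.
\item[(b)] By Hirzebruch--Mumford proportionality \cite{Mum77, Tai}, the dimension of the space of modular forms of even weight $k\to\infty$ for $\Gamma(n,2n)$ is asymptotic to $\iota\, c_g k^r$, where
$$c_g=2^{(g-1)(g-2)/2}\prod_{j=1}^g\frac{(j-1)!}{(2j)!}\,|B_{2j}|$$
and the $B_{2j}$ are the Bernoulli numbers.
\item[(c)] By Chardin's theorem \cite{Ch}, the Hilbert function of an irreducible projective variety $X$ of dimension $r$ is at most $\deg X\cdot\binom{D+r}{r}$ in every degree $D$.
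\end{enumerate}

\begin{proposition}\label{prop:hilbert}
Inequality \eqref{eq:hilbert} holds for all $g\geq2$ and $D\geq1$.
\end{proposition}

\begin{proof}
By (a) and (b), $\deg X_{g,n}\leq r!\,\iota\,c_g2^{-r}$. By (c), it follows that
$$\dim(S/I_{g,n})_D\leq\iota\,c_g\,2^{-r}(D+r)^r.$$
We have $2\iota\leq n^{g(2g+1)}4^g\leq n^{4r}$. Moreover,
$$\frac{|B_{2j}|}{(2j)!}=\frac{2\zeta(2j)}{(2\pi)^{2j}}\leq\frac4{32^j}\qquad\text{and}\qquad (j-1)!\leq (j/2)^{j-1}\leq(g/2)^j .$$
These give $c_g\leq2^{r+1}32^{-r}(g/2)^r$, and \eqref{eq:hilbert} follows.
\end{proof}

\noindent{\bf Solutions of infinite level.}\\
By \eqref{eq:lin}, a solution on $\ZZ[\half]^{2g}$ extends uniquely to a locally constant function on the $2$-adic space $\QQ_2^{2g}$. The functions so obtained are Mumford's {\it theta functions} \cite[\S10]{Mum3}, for the pairing inverse to $e$. He proves that those vanishing on no coset of $\half\Lambda$ come from abelian varieties (\S10), and that over $\CC$ these are the analytic ones (\S12). Every other nonzero one is induced along a cusp from such a function of smaller genus (\S11). In coordinates, with $\ZZ_2$ denoting the $2$-adic integers, these results read as follows.

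\begin{theorem}[{\bf Mumford} {\cite[\S\S10--12]{Mum3}}]\label{thm:mumford}
Let $\Theta$ be a nonzero solution on $\ZZ[\half]^{2g}$. There are $0\leq h\leq g$, $\tau\in\HH_h$, $c\in\CC^*$, $\eta\in\half\Lambda$ and $\sigma\in\Sp_{2g}(\ZZ_2)$ such that, for all $\alpha$,
$$
e(\eta/2,\alpha)\,\Theta(\alpha+\eta)=c\lim_{y\to+\infty}\Theta_{\tau_y}(\sigma\alpha),\qquad \tau_y=\begin{pmatrix}\tau&0\\0&iy\,1_{g-h}\end{pmatrix}.
$$
\end{theorem}

\begin{corollary}\label{cor:mumford}
Let $n\geq4$ be a power of two. The restriction to $W_n$ of a solution on $\ZZ[\half]^{2g}$ lies in the affine cone over $X_{g,n}$.
\end{corollary}

\begin{proof}
We may assume that the solution $\Theta$ is nonzero and apply Theorem \ref{thm:mumford}. For $\alpha\in W_n$, the right side depends only on $\sigma$ modulo a power of two. So we may take $\sigma\in\Sp_{2g}(\ZZ)$. By the transformation formula,
$$\Theta_{\tau_y}(\sigma\alpha)=c_y\,e(\eta_1/2,\alpha)\,\Theta_{\tau'_y}(\alpha+\eta_1)$$
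for some $c_y\in\CC^*$ and $\tau'_y\in\HH_g$, where $\eta_1\in\half\Lambda$ depends only on $\sigma$. If $\Theta|_{W_n}\neq0$, comparing the behavior of both sides under translation by $\Lambda$ gives $\eta_1\equiv\eta$ modulo $\Lambda$. After changing $c_y$, we may take $\eta_1=\eta$. Hence $\Theta|_{W_n}$ is a limit of multiples of the points $\Theta_{\tau'_y}|_{W_n}$.
\end{proof}

\end{document}
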